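# Non-orientable Sol 3-manifolds of arbitrary conductor, and Stevenhagen's conjecture for real quadratic orders

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

### Known results

The *discriminant* $D$ of an orientable Sol torus bundle with monodromy $\phi$ is the discriminant of the order $\mathbb Q[\phi]\cap M_2(\mathbb Z)$. We give a non-orientable Sol manifold the discriminant of its orientation double cover. Write $D=f^2D_0$ with $D_0$ fundamental, and call $f$ the *conductor*. Tian, Wang and Wang prove the following [TWW, 2.4, 3.7, 3.8, 4.1].

* **(T1)** Commensurability classes of Sol 3-manifolds correspond bijectively to fundamental discriminants $D_0>1$. A class is achiral if and only if no prime $\equiv3\pmod4$ divides $D_0$.
* **(T2)** An achiral Sol torus bundle of discriminant $D$ exists if and only if $16\nmid D$ and no prime $\equiv3\pmod4$ divides $D$.
* **(T3)** A non-orientable Sol manifold of discriminant $D$ exists if and only if $x^2-Dy^2=-4$ is soluble in integers.

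Their main theorem says that achiral classes have density zero, and that among them the classes containing a non-orientable manifold have density
$$1-\rho=0.5805\ldots,\qquad \rho=\prod_{i\ge1}(1+2^{-i})^{-1}.$$
The second statement rests on Stevenhagen's conjecture [St1] on $x^2-dy^2=-1$ for *squarefree* $d$. Koymans and Pagano [KP] proved that conjecture, after partial results in [FK, CKMP].

For arbitrary orders, Stevenhagen [St2] derived a density from an unproved equidistribution hypothesis; see [BS] for numerical evidence. To my knowledge this conjecture has remained open. The theorem of [KP] places the lower and upper densities between $0.549$ and $0.581$, but it does not control the fundamental unit modulo the conductor.

### New results

For a prime $p\equiv1\pmod 4$, let $e_p$ be the largest power of $2$ dividing $p-1$. Define a multiplicative function $\delta$ by
$$\delta(p^k)=1-\frac{p\,(1-2/e_p)}{2(p+1)}\quad(p\equiv1\bmod 4,\ k\ge1),\qquad \delta(2)=\frac89,$$
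and $\delta=0$ on all other prime powers. Put
$$\Theta=(1-\rho)\prod_{p\equiv1\ (4)}\Big(1-\frac{1-2/e_p}{2p(p+1)}\Big)\approx0.573 .$$

**Theorem 1.**

(a) Let $f\ge1$. Among achiral commensurability classes of Sol 3-manifolds, ordered by discriminant, those containing a non-orientable manifold of conductor $f$ have density $(1-\rho)\delta(f)$.

(b) Among all discriminants of achiral Sol torus bundles, the discriminants of non-orientable Sol manifolds have density $\Theta$.

The density $1-\rho$ of [TWW] is the case $f=1$ of (a).

**Theorem 2** (Stevenhagen's conjecture without the squarefree hypothesis). Among positive integers $D$ divisible neither by $4$ nor by a prime $\equiv3\pmod4$, those for which $x^2-Dy^2=-1$ is soluble have density $\Theta$.

Both follow from the next theorem. Let $\mathcal D$ be the set of squarefree $d>1$ with no prime factor $\equiv3\pmod4$, and let $\mathcal D(X)=\mathcal D\cap[1,X]$.

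**Theorem 3.** Let $f$ be a positive integer whose prime factors are all $\equiv1\pmod4$. Define $\mathcal D'\subset\mathcal D$ by prescribing the parity of $d$ and the symbol $(d/p)\in\{0,\pm1\}$ for each $p\mid f$. Let $P$ be the set of $p\mid f$ with prescribed symbol $+1$. Then the $d\in\mathcal D'$ for which $x^2-df^2y^2=-1$ is soluble have relative density
$$(1-\rho)\prod_{p\in P}\frac2{e_p}.$$

### Method and credit

We encode solubility in a $2$-adic matrix of Fox derivatives, in the spirit of Koch [Ko] and Morishita [Mo], and show that it behaves like a Haar-random matrix. From Smith [Sm] we take the idea of varying prime factors over a grid, so that one random term dominates terms with few possible values. The use of the infinite place, and of a spin symbol attached to an involution, is inspired by [KP] and [FIMR, §12].

The main new step is Proposition 4.1. It handles all the higher pairings, including those involving the conductor, by a single variation. No theorem of [KP] or [Sm] is used.

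Besides class field theory and standard analytic estimates, we use two published results.

* **(L)** (Landau–Selberg–Delange.) The size of $\mathcal D(X)$ is asymptotic to a positive multiple of $X/\sqrt{\log X}$. Conditions at finitely many primes $p\not\equiv3\pmod 4$ are asymptotically independent: $p\mid d$ has probability $1/(p+1)$, and for odd $p$ the values $(d/p)=\pm1$ are equally likely.
* **(FK)** (Fouvry–Klüners [FK].) Let $r_4(d)$ be the $4$-rank of the narrow class group of $\mathbb Q(\sqrt d)$. The mean of $2^{r_4(d)}$ over $\mathcal D(X)$ is bounded.

In §§2–6 we fix $f,\mathcal D',P$ as in Theorem 3.

## 2. A matrix criterion

Let $\chi_n$ be the $\pm1$-valued character of $\mathbb Q(\sqrt n)$. For distinct primes $q,s\not\equiv3\pmod4$, define $\ell(q,s)\in\mathbb F_2$ by $\chi_s(\mathrm{Frob}_q)=(-1)^{\ell(q,s)}$. By quadratic reciprocity $\ell$ is symmetric.

### A presentation

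Let $S\supset P$ be a finite set of primes $\not\equiv3\pmod 4$. For $p\in P$, fix a Dirichlet character $\nu_p$ modulo $p$ of order $e_p$. For the other $s\in S$, put $\nu_s=\chi_s$. Let $o_s$ be the order of $\nu_s$.

Let $G(S)$ be the largest pro-$2$ quotient of $G_{\mathbb Q}$ that kills inertia at finite primes outside $S$, and kills the kernel of $\nu_s$ on inertia at each $s\in S$. A decomposition group at $s$ gives two commuting elements of $G(S)$:

* the inertia generator $\sigma_s$, normalised by $\nu_s(\sigma_s)=e^{2\pi i/o_s}$;
* the Frobenius element $y_s$, normalised by $\nu_s(y_s)=1$.

Let $y_\infty$ be a complex conjugation. The choices at $P$ and $\infty$ are fixed throughout.

The $\chi_s$ form a basis of the quadratic characters of $G(S)$, dual to the $\sigma_s$. So the free pro-$2$ group $F(S)$ on the $\sigma_s$ surjects onto $G(S)$. Choose lifts $Y_s,Y_\infty\in F(S)$ of $y_s,y_\infty$.

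**Lemma 2.1.** As a pro-$2$ group, $G(S)=\langle\sigma_s\mid\sigma_s^{o_s},\ [\sigma_s,Y_s]\ (s\in S)\rangle$.

*Proof.* Otherwise the presented group has a quotient $G'$ that is a central extension of $G(S)$ by $\mathbb Z/2$. The map $G_{\mathbb Q}\to G(S)$ lifts to $G'$ locally at every finite prime: use $\sigma_s,Y_s$ at $s\in S$, and an unramified lift elsewhere. The obstruction in $\mathrm{Br}(\mathbb Q)[2]$ thus vanishes at all finite places, so it is zero.

A global lift differs from the local lifts by local quadratic characters, almost all unramified. Over $\mathbb Q$ there is a quadratic character with the same restrictions to inertia. After twisting by it, the lift factors through a section $G(S)\to G'$ sending each $\sigma_s$ to $\sigma_s$. This section is surjective, a contradiction. ∎

### The matrix

Let $d\in\mathcal D'$, let $K=\mathbb Q(\sqrt d)$, let $Q$ be the set of primes dividing $d$, and take $S=Q\sqcup P$. Define a $Q\times S$ matrix $\bar M$ over $\mathbb F_2$ by
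$$\bar M_{qs}=\ell(q,s)\quad(s\ne q),\qquad \bar M_{qq}=\sum_{s\in Q\setminus\{q\}}\ell(q,s).$$
Its $Q\times Q$ block is the symmetric Rédei matrix $R$. Let $\mathbf 1$ be the indicator vector of $Q$, and let $\mathbf e_s$ be the standard basis vectors. Then $\bar M\mathbf 1=0$. The rows of $\bar M$ sum to zero, because $(d/p)=1$ for $p\in P$. Put
$$U=\ker R\ \subset\ V=\ker\bar M .$$
By Rédei's theorem, $\dim U=r_4(d)+1$.

Let $\partial_s:F(S)\to\mathbb Z_2$ be the Fox derivative at $\chi_d$. This is the continuous map satisfying
$$\partial_s(gh)=\partial_sg+\chi_d(g)\,\partial_sh,$$
with value $1$ on $\sigma_s$ and $0$ on the other generators. Regard $R_{qq}$ as $0$ or $1$, and put $Y'_q=Y_q\sigma_q^{R_{qq}}$, so that $\chi_d(Y_q')=1$. Define a $Q\times S$ matrix $M$ and a row $M_\infty$ by
$$M_{qs}=\partial_sY'_q,\qquad (M_\infty)_s=\partial_sY_\infty .$$
Thus $M_{qs}=\partial_sY_q$ for $s\ne q$, and $M_{qq}=\partial_qY_q-R_{qq}$.

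Since $(-1)^{\partial_s}=\chi_s$, the matrix $M$ reduces to $\bar M$, and $M_\infty$ is even. Since $\sum_{q\in Q}\partial_q=(1-\chi_d)/2$, we have $M\mathbf 1=0$ and $M_\infty\mathbf 1=0$.

Let $\mathbb T=\mathbb Q_2/\mathbb Z_2$, and identify $\mathbb T[2]$ with $\mathbb F_2$. Put
$$T=\prod_{p\in P}\mathbb T[e_p],\qquad H=\mathbb F_2^Q\times T,\qquad Z=\{u\in\mathbb T^Q\times T:2Mu=0\}.$$
Define $\pi:Z\to H$ and $\varphi:H\to\mathbb F_2$ by
$$\pi(u)=(Mu,u_P),\qquad \varphi(h,t)=\sum_qh_q+\sum_p\frac{e_p}2t_p .$$

**Lemma 2.2.**

(a) The map $u\mapsto\psi_u=\sum_s u_s\partial_s$ identifies $Z$ with the group of cocycles $G(S)\to\mathbb T(\chi_d)$.

(b) For $u\in Z$ we have $M_\infty u=\varphi(\pi u)$.

(c) The order of conductor $f$ has a unit of norm $-1$ if and only if $\varphi(\pi Z)=0$. For odd $d$ the same holds for conductor $2f$. In particular, this is the criterion for solubility of $x^2-df^2y^2=-1$.

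(d) Alter one row of $M$ so that the rows sum to $M_\infty-\sum_p(e_p/2)\mathbf e_p^{\mathsf T}$. This changes neither $\bar M$, $Z$, $\pi$, nor the relation $M\mathbf 1=0$.

*Proof.* (a) Apply Lemma 2.1 to $(\psi_u,\chi_d):F(S)\to\mathbb T\rtimes\{\pm1\}$. The relations at $q\in Q$ say that $2\psi_u(Y'_q)=0$. Those at $p\in P$ say that $e_pu_p=0$.

(b) A character $\eta:G_K\to\mathbb T$ extends to a cocycle $G_{\mathbb Q}\to\mathbb T(\chi_d)$ exactly when $\eta(g^2)=0$ for all $g\notin G_K$. By the transfer, this says that its idele class character is trivial on the ideles of $\mathbb Q$. The cocycle factors through $G(S)$ exactly when $\eta$ is unramified at all finite places not above $P$. Hence the restrictions of the $\psi_u$ to $G_K$ are exactly the characters of $2$-power order of the narrow ring class group of conductor $f_0=\prod_{p\in P}p$.

Apply Artin reciprocity to $\sqrt d$. The prime above $q\in Q$ contributes $\psi_u(Y'_q)$. The two primes above $p\in P$ together contribute the value of a local character at $-1$, which is $(e_p/2)u_p$. The real places contribute $\psi_u(y_\infty)=M_\infty u$. All these terms are killed by $2$, and (b) follows.

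(c) The order of conductor $f_0$ has a unit of norm $-1$ exactly when $y_\infty$ is trivial in its narrow class group. By (b) and its proof, this means $\varphi(\pi Z)=0$.

To pass from $f_0$ to $f$ or $2f$, we may assume that the fundamental unit $\varepsilon$ of $K$ has norm $-1$. The order of conductor $g$ contains an odd power of $\varepsilon$ exactly when $\varepsilon$ has odd order in $(\mathcal O_K/g)^\times/(\mathbb Z/g)^\times$. This can be checked one prime at a time, and an odd prime power $p^k$ may be replaced by $p$.

The group has odd order for ramified odd $p$, and for $g=2$ when $d$ is odd. For inert $p\equiv1\pmod4$ it is cyclic of order $p+1\equiv2\pmod4$, and $\varepsilon$ is a square in it because its norm is a square modulo $p$. So only the primes in $P$ impose a condition.

(d) By (b), the linear form added to the row vanishes on $Z$. By Pontryagin duality it is a $\mathbb Z_2$-combination of the rows of $2M$ and the forms $e_p\mathbf e_p^{\mathsf T}$. Up to the latter forms, the alteration is therefore left multiplication by a matrix congruent to $I$ modulo $2$. ∎

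## 3. The random model

Fix $\bar M$. A *lift* is any matrix $M$ over $\mathbb Z_2$ that reduces to $\bar M$ and satisfies $M\mathbf 1=0$. Define $Z$ and $\pi$ for a lift as above. For $j\ge0$ put
$$V_j=2^jZ[2^{j+1}]\subset\mathbb F_2^S,\qquad H_j=\pi(Z[2^j]),$$
and define
$$\gamma_j:V_j\to H/H_j,\qquad \gamma_j(2^ju)=\pi(u).$$
Call $\mathbf h_j=(\gamma_0,\dots,\gamma_j)$ the *history* of $M$ up to level $j$. The spaces $V_j$ decrease and contain $\mathbf 1$, and $\gamma_j(\mathbf 1)=0$.

The history of the matrix attached to $d$ does not depend on the choices in §2. Indeed, $Z$ is an intrinsic group of cocycles, and conjugating $Y'_q$ changes the $2$-torsion element $\psi(Y_q')$ only by a sign.

Choose $J\subset Q$ indexing a basis of the column space of $R$. As $R$ is symmetric, $R_{JJ}$ is invertible. Let $\Sigma(M)$ be the Schur complement of $M_{JJ}$ in $M$.

**Lemma 3.1.** Let $j\ge1$.

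(a) The map $\gamma_0$ depends only on $\bar M$, and $V_1=V$. The history $\mathbf h_{j-1}$ determines $V_j$ and $H_j$. If $V_j=\langle\mathbf 1\rangle$, then $\pi Z=H_j$.

(b) If two lifts have the same $\mathbf h_{j-1}$, their maps $\gamma_j$ differ by an element of
$$\mathcal G_j=\mathrm{Hom}\big(V_j/\langle\mathbf 1\rangle,\ \mathbb F_2^Q/(\mathbb F_2^Q\cap H_j)\big).$$

(c) Replacing $M$ by $M+2^jM'$, where $M'\mathbf 1=0$, preserves $\mathbf h_{j-1}$ and adds $M'\bmod 2$ to $\gamma_j$.

(d) The history $\mathbf h_j$ depends only on $\Sigma(M)\bmod2^{j+1}$.

*Proof.* Directly from the definitions, $u\in Z$ lies in $2Z$ if and only if $\pi(u)\in2H$. Hence
$$V_j=\gamma_{j-1}^{-1}\big((2H+H_{j-1})/H_{j-1}\big),\qquad H_{j-1}\cap2H=2H_j .$$
Also $H_j/H_{j-1}$ is the image of $\gamma_{j-1}$. Since $4\mid e_p$, these facts give (a).

For (b), let $h\in H$ represent the difference of the two maps at some $v\in V_j$. Equality of the maps $\gamma_{j-1}$ gives $2h\in H_{j-1}\cap2H=2H_j$. So $h\in H_j+H[2]$. Finally $H[2]=\mathbb F_2^Q+H_1$.

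For (c), the group $Z[2^{j+1}]$ is unchanged, and $\pi(u)$ changes by $M'(2^ju)$.

For (d), the history $\mathbf h_j$ depends only on $M\bmod 2^{j+1}$. By block elimination, two lifts with the same $\Sigma$ modulo $2^{j+1}$ are related modulo $2^{j+1}$ by $M\mapsto gMg'$. Here $g,g'\equiv I\pmod2$, and $g'$ preserves the $P$-coordinates of every vector. Such a change preserves histories. ∎

By (b) and (c), for a Haar-random lift, $\gamma_j$ is uniform on a $\mathcal G_j$-torsor once $\mathbf h_{j-1}$ is given. The dual of $\mathcal G_j$ is $W_j\otimes(V_j/\langle\mathbf 1\rangle)$, where
$$W_j=(\mathbb F_2^Q\cap H_j)^\perp\subset(\mathrm{im}\,R)^\perp=U.$$

Fix a history $\mathbf h_{j-1}$, one possible extension $\gamma_j^*$, and a nonzero element $c=\sum_kw_k\otimes v_k$ of this dual. The associated *test function of level $j$* is
$$\Phi(M)=(-1)^{\sum_kw_k\cdot(\gamma_j-\gamma^*_j)(v_k)}$$
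if $M$ has history $\mathbf h_{j-1}$, and $\Phi(M)=0$ otherwise. We write $\Phi(d)$ when $M$ is attached to $d$.

The number of test functions of level $j$ is bounded in terms of $j$ and $\dim V$. Fourier inversion and induction on the level therefore give:

> **(★)** If all test functions of level at most $j$ have sufficiently small mean over a family of lifts, then the distribution of $\mathbf h_j$ in that family is as close as we wish to its Haar distribution. This is uniform for bounded $\dim V$.

**Lemma 3.2.** Suppose $\dim U=k+1$. For a Haar-random lift,
$$\Pr\big(\varphi(\pi Z)=0\big)=\frac1{2^{k+1}-1}\prod_{p\in P}\frac2{e_p}.$$
Moreover $\Pr(V_j\ne\langle\mathbf 1\rangle)\to0$ as $j\to\infty$, uniformly for bounded $k$.

*Proof.* Write $M=(A\mid C)$ with $A$ square. The Schur complement of $A_{JJ}$ in $A$ is twice a Haar-random $(k+1)\times(k+1)$ matrix with zero row sums. So $A$ almost surely has corank one, and the law of its largest nonzero elementary divisor $2^i$ depends only on $k$. Since $2^{i+1}(\prod_p e_p)Z\subset\mathbb T\mathbf 1$, the second assertion follows.

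Let the primitive row $\lambda$ span the left kernel of $A$. Then $\pi Z$ is the kernel of the character $(h,t)\mapsto\lambda h-\lambda Ct$ of $H$. So $\varphi$ kills $\pi Z$ exactly when it is a multiple of this character. The multiple must be odd, since $\varphi$ is nonzero on $\mathbb F_2^Q$. Thus the condition is
$$\lambda\equiv\mathbf 1^{\mathsf T}\pmod2,\qquad \lambda C_p\equiv e_p/2\pmod{e_p}\quad(p\in P).$$

Left multiplication by invertible matrices $g$ with $\bar gR=R$ preserves the law of $A$. These matrices act transitively on the nonzero vectors of the left kernel of $R$. So the first congruence has probability $1/(2^{k+1}-1)$. Given it, the numbers $\lambda C_p$ are independent and uniform in $2\mathbb Z_2$, because the rows of $\bar M$ sum to zero. ∎

## 4. Varying one prime over a grid

We now regard $Q$ as a set of *positions*, which different primes may occupy. Fix $\bar M$ and a test function $\Phi$ of level $j\ge1$. Put
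$$V^+=\{v\in\mathbb F_2^S:(\bar Mv)_J=0\}.$$
This space contains $V$ and has dimension $\dim U+|P|$.

Suppose that distinct positions, labelled $0,1,\dots,j$, satisfy the following conditions.

* **(G1)** The *grid positions* $1,\dots,j$ lie in $J$, and every $v\in V^+$ is constant on them.
* **(G2)** We have $\sum_kw_k(b)\,\big(v_k(0)+v_k(1)\big)=1$, where $b=1$ if $j\ge2$, and $b=0$ if $j=1$.

Fix the primes in all other positions, with product $d_0$. Let $\mathcal X_1,\dots,\mathcal X_j$ be disjoint sets, each consisting of $n\ge2$ primes $\equiv1\pmod4$ not dividing $fd_0$. Put $\mathcal X=\prod_i\mathcal X_i$. Let $S_0$ consist of these grid primes, the prime divisors of $d_0$, and $P$.

Call a prime $a\equiv1\pmod4$ outside $S_0$ *admissible* if, for every $x\in\mathcal X$, the integer $d_0ax_1\cdots x_j$ lies in $\mathcal D'$ and has matrix $\bar M$, with $a$ in position $0$. Assume that admissible primes exist. Put
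$$L=\mathbb Q\big(\sqrt{zz'}:z,z'\in\mathcal X_i,\ 1\le i\le j\big),\qquad\Gamma=\mathrm{Gal}(L/\mathbb Q),\qquad\Lambda=\mathbb F_2[\Gamma].$$
The admissible primes, the non-grid primes of $S_0$, and $\infty$ all split completely in $L$.

Let $E$ be the maximal elementary abelian $2$-extension of $L$ unramified outside $S_0$ and $2f\infty$. We write the $\Lambda$-module $\mathrm{Gal}(E/L)$ additively. For $\epsilon:\mathcal X\to\{0,1\}$ put
$$\hat\epsilon=\sum_{x\in\mathcal X}\epsilon(x)\beta_x\in\Lambda,\qquad\beta_x=\prod_{i=1}^j(1+\sigma_{x_i}).$$

**Proposition 4.1.** Fix an admissible $a_0$ and a prime $\mathfrak a_0$ of $L$ above it. There is a set $\mathcal F$ of at most $\exp(Cn^{j-1})$ functions $\mathcal X\to\{0,\pm1\}$, where $C$ depends only on $j$ and $\dim V^+$, with the following property. If $a\ne a_0$ is admissible and $\mathfrak a\mid a$ satisfies
$$\mathrm{Frob}_{\mathfrak a}=\mathrm{Frob}_{\mathfrak a_0}+\hat\epsilon\,y_\infty\quad\text{in }\mathrm{Gal}(E/L),\tag{1}$$
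then the function $x\mapsto(-1)^{\epsilon(x)}\Phi(d_0ax_1\cdots x_j)$ belongs to $\mathcal F$.

*Proof.* **Step 1: a ring of functions.** For $I\subset\{1,\dots,j\}$, let $\mathrm{Fun}_I$ be the module of functions $\mathcal X\to\mathbb Z_2$ depending only on the coordinates in $I$. Put
$$\mathcal A_k=\sum_I2^{\max(|I|-k,\,0)}\,\mathrm{Fun}_I,\qquad\mathcal A=\mathcal A_0,\qquad\bar{\mathcal A}=\mathcal A/2\mathcal A .$$
Then $\mathcal A_k\mathcal A_l\subset\mathcal A_{k+l}$. An odd-valued $g\in\mathcal A$ is a unit, since $g^{2^i-1}\to g^{-1}$. Write $[g]$ for the class of $g$ in $\bar{\mathcal A}$. Note that an even-valued function can have a nonzero class.

Let $\chi^a$ be the character whose value at $g$ is the function $x\mapsto\chi_{d_0ax_1\cdots x_j}(g)$. It takes values in $\mathcal A^\times$. Modulo $2\mathcal A$ it is independent of $a$ and factors through $\Gamma$.

The resulting ring map $\Lambda\to\bar{\mathcal A}$ sends $1+\sigma_z$, for $z\in\mathcal X_i$, to the class of twice the indicator function of $x_i=z$. It is therefore surjective, and it sends $\hat\epsilon$ to $[2^j\epsilon]$.

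**Step 2: a spin computation.** By class field theory, (1) gives an element $\alpha\in L^\times$ such that:

* $\alpha$ is a local square at all finite places above $S_0$ and $2f$;
* $\alpha$ has odd valuation exactly at $\mathfrak a$ and $\mathfrak a_0$;
* $\alpha$ is negative at the real place $\tau\infty$ exactly when $\tau$ occurs in $\hat\epsilon$.

Let $\zeta\in\Lambda$ be the sum of those $\tau\ne1$ for which $\alpha$ is a nonsquare at $\tau\mathfrak a$. Define $\zeta_0$ in the same way using $\mathfrak a_0$. For $\beta\in\Lambda$, put
$$\mathsf s(\beta)=\sum_{\{\tau,\tau'\}}(\tau\tau'+1),$$
where the sum is over two-element subsets of the support of $\beta$. Below, each $*$ denotes an unspecified element of $\mathbb F_2$. We claim that
$$\zeta+\zeta_0=\mathsf s(\hat\epsilon)+*.\tag{2}$$

Fix $\tau\ne1$, and write Hilbert symbols additively. The coefficient of $\tau$ in (2) asserts that
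$$\sum_{\{w,\tau w\},\ w\ne\tau w}(\alpha,\tau\alpha)_w=0,\tag{3}$$
because only real places and the places $\mathfrak a,\tau\mathfrak a,\mathfrak a_0,\tau\mathfrak a_0$ can contribute.

Write $L=L^\tau(\sqrt\Delta)$, and put $t=\alpha+\tau\alpha$ and $\nu=\alpha\cdot\tau\alpha$. If $t=0$, every term of (3) vanishes. Otherwise consider the Brauer class
$$(2t,-\Delta\nu)+(2,\nu)$$
over $L^\tau$. At a place split in $L$ it equals $(t,-\nu)=(\alpha,\tau\alpha)_w$. It vanishes at each nonsplit place, which is necessarily finite:

* If locally $\alpha=(r+s\sqrt\Delta)^2$, then $\nu$ is a square and $2t=4(r^2+\Delta s^2)$. Both terms vanish.
* Otherwise the place is odd and inert, and after scaling by squares both $\alpha$ and $\Delta$ are units. If $t$ is a unit, both terms vanish. If not, the identity $t^2-4\nu=\Delta s^2$ shows that $-\Delta\nu$ is a square, and again both terms vanish.

Reciprocity over $L^\tau$ now gives (3), and hence (2).

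For $\beta,\beta'$ of augmentation zero we have $\mathsf s(\beta+\beta')=\mathsf s(\beta)+\mathsf s(\beta')+\beta\beta'$. Each $\beta_x$ is the sum of the elements of a subgroup of order $2^j$, so $\mathsf s(\beta_x)=2^{j-1}\beta_x$ in $\Lambda$. For $x\ne x'$, the product $\beta_x\beta_{x'}$ maps to zero in $\bar{\mathcal A}$. Therefore
$$\mathsf s(\hat\epsilon)\longmapsto\begin{cases}[2\epsilon]&j=1,\\0&j\ge2.\end{cases}\tag{4}$$

**Step 3: comparing Fox derivatives.** Put $S_1=S_0\cup\{a_0\}$ and $S_2=S_1\cup\{a\}$. Independently of $a$, fix decomposition groups and lifts $Y_q$ for $G(S_1)$, using a prime above $\mathfrak a_0$ at $a_0$. For $G(S_2)$, start with the same decomposition groups, and one above $\mathfrak a$.

By Shapiro's lemma, $\alpha$ defines a cocycle $G_{\mathbb Q}\to\Lambda$. Its value at $g\in G_L$ is the sum of those $\tau$ for which $g$ moves $\sqrt{\tau\alpha}$. By the local properties of $\alpha$, it factors through $G(S_2)$ and is a coboundary on each decomposition group at $S_0$. Let $\theta$ be its image in $\bar{\mathcal A}$. Then
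$$\theta(\sigma_a)=\theta(\sigma_{a_0})=1,\qquad\theta(y_\infty)=[2^j\epsilon],\qquad\theta(y_{a_0})=\zeta_0+*.$$

We arrange that $\theta$ vanishes on all the chosen decomposition groups at $S_0$. This is automatic at primes split in $L$. At a grid prime, write $\theta(g)=(g-1)r$ on the decomposition group. The image under $\theta$ of $\ker(G(S_2)\to G(S_1))$ is a $\Lambda$-submodule containing $1$, so it is all of $\bar{\mathcal A}$. Choose $h$ in this kernel with $\theta(h)=r$. Then
$$\theta(hgh^{-1})=(g-1)(r-\theta(h))=0.$$
Conjugate the decomposition group by $h$. This changes nothing in $G(S_1)$.

For $q\in S_1\cup\{\infty\}$, choose $Y_q\in F(S_2)$ reducing to the previous lift when $\sigma_a$ is set to $1$. This is possible because $\sigma_a$ normally generates the kernel above.

The Fox derivatives at $\chi^a$ and at $\chi^{a_0}$ take values in $\mathcal A$. They have the same reduction $\bar\partial_s:F(S_2)\to\bar{\mathcal A}$. Comparing values on the generators gives $\theta=\bar\partial_a+\bar\partial_{a_0}$. Hence
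$$\bar\partial_aY_q=\bar\partial_{a_0}Y_q\quad(q\in S_0),\qquad\bar\partial_aY_\infty=\bar\partial_{a_0}Y_\infty+[2^j\epsilon].\tag{5}$$

It remains to choose $Y_a$. Let $G'\subset G(S_2)$ and $F'\subset F(S_2)$ be the kernels of the maps to $\Gamma$. Artin reciprocity for $\alpha$ gives, in $G'/G'^2$,
$$y_a=y_{a_0}+\hat\epsilon\,y_\infty+(\zeta+*)\sigma_a+(\zeta_0+*)\sigma_{a_0}.$$
Since $F'^2$ surjects onto $G'^2$, we can choose $Y_a$ so that the corresponding identity holds in $F'/F'^2$. Each $\bar\partial_s$ is $\Lambda$-linear on $F'/F'^2$. It kills $\hat\epsilon\,Y_\infty$, because $\partial_sY_\infty$ is even-valued and every function divisible by $2^{j+1}$ lies in $2\mathcal A$. Thus
$$\bar\partial_sY_a=\bar\partial_sY_{a_0}\qquad(s\in S_0),\tag{6}$$
and
$$\bar\partial_aY_a=\bar\partial_aY_{a_0}+\zeta+*=\bar\partial_{a_0}Y_{a_0}+\zeta_0+\zeta+*.$$
Substitute (2) and (4). The remaining constant is zero, because $\partial_aY_a$ and $\partial_{a_0}Y_{a_0}$ are even-valued. So
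$$\bar\partial_aY_a=\bar\partial_{a_0}Y_{a_0}+\begin{cases}[2\epsilon]&j=1,\\0&j\ge2.\end{cases}\tag{7}$$

**Step 4: comparing matrices.** For $x\in\mathcal X$, set the unused generators equal to $1$. This gives the data of §2 for $d_0ax_1\cdots x_j$, and the Fox derivatives there are the above ones evaluated at $x$. Alter row $1$ as in Lemma 2.2(d), and call the result $M^a(x)$. Define $M^{a_0}(x)$ in the same way. It does not depend on $a$.

Put $\iota(s)=1$ for grid positions and $\iota(s)=0$ otherwise. Let $\mathcal N$ be the module of $Q\times S$ matrices $M$ of functions on $\mathcal X$ such that
$$M\mathbf 1=0,\qquad M_{qs}\in\mathcal A_{\iota(q)+\iota(s)},\qquad\sum_qM_{qs}\in\mathcal A_{\iota(s)}.$$
The entry conditions for row $1$ follow from those for the other rows and the column sums.

Selecting the row or column belonging to $x_i$ multiplies by indicator functions in $\mathrm{Fun}_{\{i\}}\subset\mathcal A_1$. Hence $M^{a_0}\in\mathcal N$. Equations (5)–(7), together with $2^j\epsilon\in2\mathcal A_1$, give
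$$M^a-2^j\epsilon\;\mathbf e_b(\mathbf e_0-\mathbf e_1)^{\mathsf T}\ \in\ M^{a_0}+2\mathcal N.$$
By Lemma 3.1(c) and (G2), the value of $\Phi$ on the left side at $x$ is $(-1)^{\epsilon(x)}\Phi(M^a(x))$. We may therefore take
$$\mathcal F=\{x\mapsto\Phi(M(x)):M\in M^{a_0}+2\mathcal N\}.$$

**Step 5: counting $\mathcal F$.** By Lemma 3.1(d), it suffices to count the functions $\Sigma(M(x))\bmod2^{j+1}$.

By (G1), the spaces $U$ and $V^+$ have bases consisting of $\mathbf 1$ and vectors vanishing at the grid positions. Lift these to vectors with entries $0$ and $1$. Use them, for rows and columns respectively, in place of the standard basis vectors outside $J$. This changes $\Sigma$ only by constant invertible factors.

In the new matrix, the two blocks linking $J$ to the new indices are even-valued. The entry $(q,s)$ still lies in $\mathcal A_{\iota(q)+\iota(s)}$, with $\iota=0$ on the new indices. For the row $\mathbf 1$ this is the column-sum condition, and the column $\mathbf 1$ is zero.

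Deleting the grid rows and columns from $R_{JJ}$ leaves a symmetric matrix of rank at least $|J|-2j$. So there is a set $J'\subset J$ of non-grid positions with $R_{J'J'}$ invertible and $|J\setminus J'|\le2j$. The block $M_{J'J'}$ is invertible over $\mathcal A$. Eliminating it leaves a matrix
$$\begin{pmatrix}M_2&M_1\\M_1'&M_0\end{pmatrix}$$
with at most $2j+\dim V^+$ rows and columns, where $M_2$ is indexed by $J\setminus J'$. A block with subscript $k$ has entries in $\mathcal A_k$, and these vary only by $2\mathcal A_k$ as $M$ runs through $M^{a_0}+2\mathcal N$.

The block $M_2$ is pointwise invertible, and $M_1,M_1'$ are even-valued. Since
$$\Sigma=M_0-M_1'M_2^{-1}M_1,$$
we need the blocks with subscript $k$ only modulo $2^{j+1-k}$.

Modulo $2^{j+1-k}$, the summand $I=\{1,\dots,j\}$ of $2\mathcal A_k$ vanishes. Each remaining element is a sum of $j$ functions, each independent of one coordinate. So each entry has at most $2^{(j+1)jn^{j-1}}$ possibilities, and the number of entries is bounded. ∎

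## 5. Chebotarev's theorem with few exceptions

The next lemma is of a known type; see [LS] for much more general results. We include a proof of the form we need.

Fix $B\ge2$. Consider nontrivial irreducible Artin characters $\xi$ of $G_{\mathbb Q}$ whose representation has as image a $2$-group of order at most $B$, and for which the product $r(\xi)$ of the ramified primes is at most $X^B$. Call $\xi$ *exceptional* if
$$\Big|\sum_{q\le Y,\ q\nmid r(\xi)}\xi(\mathrm{Frob}_q)\Big|>Y(\log X)^{-B-3}\quad\text{for some }Y\in[X^{1/B},X].$$

**Lemma 5.1.** There are at most $(\log X)^{O_B(1)}$ exceptional characters. For large $X$, the sum of $1/r(\xi)$ over them is at most $1/\log X$.

*Proof.* Let $a_\xi$ be completely multiplicative, equal to $\xi(\mathrm{Frob}_q)$ at unramified primes $q>B^2$, and zero at the other primes.

Irreducible characters of $2$-groups are monomial. So for $\xi\ne\xi'$, the function $L(s,\xi\bar\xi')$ is a product of entire Hecke $L$-functions of bounded degree and conductor $X^{O_B(1)}$. On $\Re s\ge3/4$, the Dirichlet series of $a_\xi\bar a_{\xi'}$ equals this function times a holomorphic Euler product of size at most $X^{O_B(1)}$. Mellin inversion and the convexity bound give
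$$\sum_ia_\xi(i)\overline{a_{\xi'}(i)}e^{-i/T}\ll X^{C_1}T^{3/4},\qquad C_1=C_1(B).$$
For $\xi=\xi'$, Rankin's bound gives $O(T(\log T)^B)$, since $|a_\xi(q)|^2\le B$.

After halving the threshold, it suffices to consider $(\log X)^{O_B(1)}$ values of $Y$. Fix one, and suppose that $e$ characters are exceptional there. Take $T=Y^k$, with $k=k(B)$ so large that $X^{C_1}\le T^{1/8}$. Then
$$\Big(\sum_{q\le Y}a_\xi(q)\Big)^k=\sum_{i\le T}b_ia_\xi(i),\qquad 0\le b_i\le k!,$$
with $b_i$ independent of $\xi$. Sum the absolute values over the $e$ characters and apply Cauchy–Schwarz in $i$. This gives
$$e^2T^2(\log X)^{-2k(B+3)}\ll T\big(eT(\log X)^B+e^2T^{7/8}\big).$$
Hence $e\le(\log X)^{O_B(1)}$.

For Galois fields of bounded degree and discriminant at most a fixed power of $\log Y$, Chebotarev's theorem holds with error $O(Y(\log Y)^{-A})$ for every $A$. This follows from [LO], Stark's reduction of the exceptional zero to a quadratic subfield [Sta], and Siegel's theorem. So for large $X$ every exceptional $r(\xi)$ exceeds any given power of $\log X$. The second assertion follows. ∎

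## 6. Proof of Theorem 3

### Boxes

Fix a large integer $N$, and then a small $\kappa>0$. Let $\mathcal Q$ be the set of primes $\equiv1\pmod4$ in $(X^{\kappa^2},X^\kappa]$. Put
$$h=\sum_{q\in\mathcal Q}1/q=\tfrac12\log(1/\kappa)+o(1),$$
and let $\omega^*(d)$ count the prime factors of $d$ in $\mathcal Q$.

Let $X^{1/2}\le Y\le X$, and let $g$ be a product of at most $2N$ distinct primes of $\mathcal Q$. By (L), the proportion of $\mathcal D(Y)$ divisible by $g$ is $(1+O(N\kappa)+o(1))/g$. Computing two moments shows that, for $i\le N$,
$$h^{-i}\,\omega^*(\omega^*-1)\cdots(\omega^*-i+1)\longrightarrow1\tag{8}$$
in mean square on $\mathcal D(Y)$, as $X\to\infty$ and then $\kappa\to0$. So, with arbitrarily small error in densities, we may count tuples
$$(m,q_1,\dots,q_N),\qquad q_i\in\mathcal Q,\qquad d=mq_1\cdots q_N\in\mathcal D(X),$$
instead of integers $d$.

Cut $(X^{\kappa^2},X^\kappa]$ into $\lceil\log X\rceil^2$ intervals of equal logarithmic length. A *box* is obtained by fixing $m$ and the interval containing each $q_i$. For a constant $B$ chosen later, discard:

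* the boxes cut by the condition $d\le X$;
* the $m$ with more than $10\log\log X$ prime factors;
* the $m$ such that some exceptional $r(\xi)$ divides $2fm$;
* the primes of $\mathcal Q$ dividing some exceptional $r(\xi)$.

This removes a proportion $o(1)$ of the tuples. For the first item use (L). For the second use $\sum_{m\le Y}2^{\omega(m)}\ll Y\log Y$. For the last two use Lemma 5.1.

In each remaining box, orthogonality of characters gives the following statement, uniformly.

> **(C)** Let $E'/\mathbb Q$ be a Galois $2$-extension of degree at most $(\log X)^B$, whose irreducible representations have images of order at most $B$. Suppose its ramified primes divide $2fm$ or lie in $\mathcal Q$, and have product at most $X^B$. Then the primes in each of our intervals satisfy Chebotarev's theorem for $E'$, with relative error $o(1)$ in every conjugacy class.

### The matrix modulo 2

Divide each box into *cells* by prescribing all the $\ell(q_i,q_{i'})$, and all the $\ell(q_i,s)$ for primes $s\mid fm$. Choose the $q_i$ one at a time and apply (C) to multiquadratic fields. This shows that all cells of a box have asymptotically equal size.

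Membership in $\mathcal D'$ restricts $m$, and determines $\ell(q_N,p)$ for $p\mid f$, $p\nmid m$, in terms of the other symbols. The other symbols remain independent and uniform. From now on we consider only cells in $\mathcal D'$. On each of them $\bar M$ is constant.

Delete row and column $q_N$ from $\bar M$, obtaining $(R'\mid C')$. The symbols $\ell(q_N,q)$ make the diagonal of $R'$ uniform. Let $R_0$ be the block of $R'$ indexed by the primes of $m$. Given $R_0$, all entries in rows $q_1,\dots,q_{N-1}$ are independent and uniform, subject to the symmetry of $R'$.

Within a box, $R_0$ has asymptotically the law of the Rédei matrix of $mq_N$ with row and column $q_N$ deleted, where $q_N$ runs over its interval. Fix $q_1,\dots,q_{N-1}$, and apply (FK) and the case $i=1$ of (8) to $mq_N$. Since $\mathcal D'$ has positive density in $\mathcal D$, the corank of $R_0$ is bounded in probability over all our tuples, uniformly in $N$.

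Now add the remaining $N-1$ rows and columns one at a time. Adding a random row and column to a symmetric matrix of corank $k$ gives corank $k-1$, $k$ or $k+1$, with probabilities $1-2^{-k}$, $2^{-k-1}$ and $2^{-k-1}$. This Markov chain is irreducible and aperiodic. Its stationary distribution is
$$\mu_k=\rho\prod_{i=1}^k(2^i-1)^{-1},$$
where $\sum_k\mu_k=1$ by Euler's identity. Hence
$$\Pr(\dim U=k+1)\longrightarrow\mu_k\qquad(N\to\infty).\tag{9}$$

The *type* of position $q_i$ is the linear form $v\mapsto v(q_i)$ on $V$. Call a cell *generic* if every linear form $t$ on $V$ with $t(\mathbf 1)=1$ is the type of at least $\sqrt N$ of the positions $q_i$. We claim that the probability of lying in a generic cell tends to $1$ as $N\to\infty$.

We have $V=\langle\mathbf 1\rangle\oplus V'$ with $V'=\ker(R'\mid C')$, and $\dim V'$ is bounded in probability. At most $2^{\mathrm{corank}R_0+|P|}$ vectors vanish at all the $q_i$ and are killed by the rows belonging to $m$. Each nonzero one lies in $V'$ with probability $2^{1-N}$. So with probability tending to $1$, the space $V'$ embeds in $\mathbb F_2^{N-1}$ by the coordinates $q_1,\dots,q_{N-1}$.

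The law of $(R'\mid C')$ is invariant under simultaneous row and column operations on these coordinates. The image of $V'$ is therefore a uniformly random subspace of its dimension. The claim follows from the law of large numbers.

### The higher levels

Take a generic cell and a test function $\Phi$ of level $j$. Assume that $N$ is large in terms of $j$ and $\dim U$. We show that the mean of $\Phi$ over the cell can be made arbitrarily small.

*Choice of positions.* The forms $t$ with $t(\mathbf 1)=1$ span $V^*$, and $c\ne0$. So there are $t,g\in V^*$ with
$$t(\mathbf 1)=1,\qquad g(\mathbf 1)=0,\qquad\sum_kt(w_k)g(v_k)=1.$$
If $j\ge2$, take grid positions of type $t$ and position $0$ of type $t+g$. If $j=1$, interchange these two types. Then (G2) holds. Only $\dim U$ positions lie outside $J$, and $\dim V^+$ is bounded. So the pigeonhole principle lets us satisfy (G1) as well.

*Averaging over grids.* Fix $n$. Consider configurations of distinct primes, with $n$ ordered primes in each grid position and one in each other variable position, such that all $n^j$ resulting tuples lie in the cell.

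Given a tuple of the cell and its place in the grid, choose the remaining primes one at a time. By (C), the number of choices at each step is asymptotically independent of the previous choices. Thus the mean of $\Phi$ over the cell equals, up to $o(1)$, the mean over configurations of
$$n^{-j}\sum_{x\in\mathcal X}\Phi(d_0ax_1\cdots x_j).\tag{10}$$

*Averaging over $a$.* Fix everything in the configuration except the prime $a$ in position $0$. Form $L$ and $E$ as in §4.

The $2$-group $\mathrm{Gal}(E/\mathbb Q)$ has $O(\log\log X)$ generators, since only that many primes ramify. Schreier's bound then gives $[E:\mathbb Q]\le(\log X)^{O(1)}$. Each irreducible representation occurs in one induced from a character of $\mathrm{Gal}(E/L)$, so its image has bounded order. Hence (C) applies to $E$ if $B$ is large in terms of $f,N,\kappa,j,n$.

The conditions on $a$ prescribe its Frobenius element in a multiquadratic extension of $\mathbb Q$ lying between $L$ and $E$. Every $\hat\epsilon\,y_\infty$ acts trivially on that field, because $\hat\epsilon$ has augmentation zero. By (C), the elements $\mathrm{Frob}_{\mathfrak a}$, for primes $\mathfrak a$ of $L$ above the allowed $a$, are therefore equidistributed on a union of cosets of the subgroup $\{\hat\epsilon\,y_\infty\}$.

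In each coset choose one $\mathfrak a_0$. Up to $o(1)$, averaging over that coset amounts to choosing $\epsilon$ uniformly and then choosing $\mathfrak a$ subject to (1). Let $\mathcal F$ be the set given by Proposition 4.1. By Hoeffding's inequality, the probability that
$$\Big|\sum_{x\in\mathcal X}(-1)^{\epsilon(x)}F(x)\Big|>n^{j-1/3}$$
for some $F\in\mathcal F$ is at most $2|\mathcal F|\exp(-\frac12n^{j-2/3})$. So the mean of (10) has absolute value at most
$$n^{-1/3}+2\exp\big(Cn^{j-1}-\tfrac12n^{j-2/3}\big)+o(1).\tag{11}$$
This is arbitrarily small for large $n$.

### Conclusion

Given a desired accuracy, make the choices in the following order. First choose a bound for $k=\dim U-1$, using the tail of $(\mu_k)$. Then choose a level $j$ at which $V_j=\langle\mathbf 1\rangle$ with Haar probability close to $1$, using Lemma 3.2. Then choose $N$, $\kappa$, $n$ and $B$, and let $X\to\infty$.

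By (11) and (★), histories in every generic cell with bounded $k$ have nearly their Haar distribution. By Lemmas 2.2(c) and 3.1(a), the history decides solubility whenever $V_j=\langle\mathbf 1\rangle$. Lemma 3.2 and (9) now show that the required density exists and equals
$$\sum_{k\ge0}\frac{\mu_k}{2^{k+1}-1}\prod_{p\in P}\frac2{e_p}=\sum_{k\ge0}\mu_{k+1}\prod_{p\in P}\frac2{e_p}=(1-\rho)\prod_{p\in P}\frac2{e_p}.$$
This proves Theorem 3. ∎

## 7. Proofs of Theorems 1 and 2

Let all prime factors of $f$ be $\equiv1\pmod4$. By (L), each $p\mid f$ splits in $\mathbb Q(\sqrt d)$ with probability $p/(2(p+1))$, independently. Sum Theorem 3 over all prescriptions of the symbols. For either parity of $d\in\mathcal D$, we obtain
$$\Pr\big(x^2-df^2y^2=-1\text{ is soluble}\big)=(1-\rho)\delta(f).\tag{12}$$

**Theorem 1(a).** For such $f$, this follows from (12), (T1), (T3) and Lemma 2.2(c).

For conductor $2f$, a unit of norm $-1$ requires $D_0$ to be odd, since $x^2\equiv-4\pmod{16}$ is insoluble. For odd $D_0$ the criterion is the same as for conductor $f$. By (L), odd and even achiral fundamental discriminants occur in the ratio $\frac23:\frac13\cdot\frac14=8:1$. This gives the factor $8/9$.

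Every other conductor is divisible by $4$ or by a prime $\equiv3\pmod4$. Then $x^2-Dy^2=-4$ has a congruence obstruction, and $\delta$ vanishes. ∎

**Theorem 2.** Squares are negligible. Every other integer in question is uniquely $df^2$, with $d\in\mathcal D$ and $f$ as in (12). By (L), each fixed $f$ has weight proportional to $f^{-2}$. The integers up to $X$ with $f>F$ number $O(\#\mathcal D(X)/F+X^{3/4})$. So, separately for each parity of $d$, the density is
$$(1-\rho)\frac{\sum_f\delta(f)f^{-2}}{\sum_ff^{-2}}=(1-\rho)\prod_{p\equiv1\ (4)}\Big(1-\frac{1-\delta(p)}{p^2}\Big)=\Theta .$$
Here both sums are over $f$ composed of primes $\equiv1\pmod 4$. ∎

**Theorem 1(b).** By (T2), the discriminants of achiral torus bundles form three families: $df^2$ with $d$ odd, $4df^2$ with $d$ odd, and $4df^2$ with $d$ even. In each family, (T3) and Lemma 2.2(c) show that a non-orientable manifold exists exactly when $x^2-df^2y^2=-1$ is soluble. By the preceding proof, this has density $\Theta$ in each family. ∎
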